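\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,theorem}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{Definition}{Definition}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}{Theorem}

\def\ve{\mathbf{e}}
\def\vu{\mathbf{u}}
\def\vv{\mathbf{v}}
\def\vw{\mathbf{w}}
\def\vb{\mathbf{b}}
\def\vf{\mathbf{f}}
\def\vU{\mathbf{U}}
\def\vV{\mathbf{V}}
\def\vW{\mathbf{W}}
\def\bu{\bar{\mathbf{u}}}
\def\R{\mathbb{R}}
\def\bP{\mathbb{P}}
\def\bF{\mathbb{F}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cU{\mathcal{U}}
\def\sw{\mathsf{w}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
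\def\pv{\noindent{\bf Proof.}~}
\newcommand\Endproof{\hfill$\diamond$\medskip}

\begin{document}

\title{The uniqueness threshold for regular axisymmetric Navier--Stokes flows without swirl in weighted energy spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An axisymmetric velocity without swirl which belongs, together with its vorticity, to $L^2((1+r^2)^{-\gamma/2}dx)$, where $r$ is the distance to the axis and $0<\gamma<2$, is known to generate a global regular solution of the 3D Navier--Stokes equations. We prove that uniqueness holds in this class if and only if $\gamma\le 1$. For $\gamma>1$ we construct $\mathcal C^\infty$ data, arbitrarily close to any given test field with the same symmetry, which have a continuum of regular solutions. There is no external force, the pressure is the usual one, and the solutions are smooth up to the initial time. A variant of the construction shows that uniqueness of flows without swirl also fails for smooth data of finite energy. The proofs do not use a computer.
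\end{abstract}

\section{Introduction}

By the theorem of Leray \cite{Le34}, the Cauchy problem on $\R^3$
\begin{equation*}(NS)\left\{\begin{matrix}
\partial_t\vu=\Delta\vu-(\vu\cdot\nabla)\vu-\nabla p\cr\cr
\nabla\cdot\vu=0,\qquad \vu(0,\cdot)=\vu_0
\end{matrix}\right.\end{equation*}
has a global weak solution for every divergence free $\vu_0\in L^2$. Much more is true when $\vu_0$ belongs to $H^1$ and is axisymmetric without swirl, that is, of the form $u_r(r,z)\ve_r+u_z(r,z)\ve_z$ in cylindrical coordinates. The quantity $\omega_\theta/r$ is then transported and diffused without stretching, and the solution is regular and unique for all times. This goes back to Ladyzhenskaya \cite{La68} and to Ukhovskii and Yudovich \cite{UY68}; see also \cite{LMNP,LR16}.

Leray's theorem has been extended to several classes of data with infinite energy: uniformly locally square integrable data which decay, or whose oscillation decays, at infinity \cite{LR02,KT}, and data in weighted $L^2$ spaces \cite{BKT,FL20}. Fern\'andez-Dalgo and Lemari\'e-Rieusset \cite{FL21} obtained a weighted version of Ladyzhenskaya's theorem. Let
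$$\Phi_\gamma(x)=(1+r^2)^{-\gamma/2},\qquad r=\sqrt{x_1^2+x_2^2}.$$
If $0\le\delta\le\gamma<2$ and if $\vu_0$ is axisymmetric without swirl, with $\vu_0\in L^2(\Phi_\gamma dx)$ and $\nabla\vu_0\in L^2(\Phi_\delta dx)$, they construct a global solution which keeps these properties. It is obtained by compactness, and its uniqueness is not addressed.

There are good reasons to expect uniqueness. Locally the solution is a strong one, and the weight excludes the parasitic solutions driven by a harmonic pressure. However, the weighted energy balance for the difference $\vw$ of two solutions contains the term
$$\int ((\vw\cdot\nabla)\vu)\cdot\vw\ \Phi_\gamma\,dx,$$
in which no weight is left for $\nabla\vu$. A vortex ring of large radius $\rho$ contributes to $\int|\nabla\vu|^2\Phi_\delta\,dx$ about $\rho^{1-\delta}$ times the enstrophy of its cross-section. When $\delta\le1$, all cross-sections are therefore uniformly controlled. When $\delta>1$, the datum may contain a sequence of rings which evolve on shorter and shorter time scales. We shall prove that $\delta=1$ is exactly the threshold for uniqueness.

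Let us recall what is known about non-uniqueness in energy classes. Jia and \v Sver\'ak \cite{JS} proposed to derive it from the instability of a self-similar solution. Albritton, Bru\'e and Colombo \cite{ABC} did so with an external force, by bending Vishik's unstable planar vortex \cite{Vi} into a ring. For the unforced equations, Hou, Wang and Yang \cite{HWY} gave a computer-assisted proof, and Hou, Qin, Song and Zhang \cite{HQSZ2}, whose work is the closest to ours, gave an analytic proof based on a cascade of Gaussian swirls. Non-uniqueness of flows without swirl is the subject of the papers of Ionescu, Jia and Palasek \cite{IJP} and of Cadiot, Ionescu, Jia and Palasek \cite{CIJP}, which follow the self-similar route. In these constructions the solutions separate at a singular point of the datum, which does not belong to $H^1_{\rm loc}$. This cannot happen in the class of \cite{FL21}. Our solutions are smooth, and their difference comes from spatial infinity.

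The building block is Taylor's decaying eddy \cite{Ta18}, the exact planar solution
$$\bu(t,y)=t^{-2}y^\perp e^{-|y|^2/4t}.$$
Its Reynolds number is $1/t$. We prove that its profile has exactly one unstable mode, an instability which is known from numerical computations \cite{CM}. If the eddy is started at time $1/A$, it multiplies a small perturbation by about $e^{\lambda A}$ and then dies out, so that the amplification stops by itself. We bend the eddy into a thin ring and put a sequence of such rings along the axis, very far from each other. Through the pressure, a perturbation of ring $k+1$ creates a weak strain around ring $k$, which amplifies it. The loss due to the distance is polynomial and the gain is exponential. Thus a perturbation which is sent off to infinity keeps a fixed effect on the first ring.

The passage from a planar vortex to a ring is an idea of \cite{ABC}. Cascades from small to large scales were used to produce non-uniqueness by Coiculescu and Palasek \cite{CP}. Chains of unstable vortices appear, for the planar Euler equations, in \cite{Co,HQSZ1}; in particular \cite{HQSZ1} couples second angular modes through the strain of a quadrupole, and measures this coupling by a Laplace transform, as we do. Three further difficulties have to be overcome here. Each vortex must be followed during its whole viscous life. The curvature of a ring excites the instability much more than the signal does, and has to be compensated in the datum. Finally, the main effect of a distant source is to displace a ring, and this effect must be removed exactly before the strain can be seen.

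\section{Main results.}

For short, a vector field is called \emph{symmetric} if it is axisymmetric without swirl. Equivalently, it is invariant under the action of $O(2)$ on $(x_1,x_2)$.

\begin{Definition}
Let $0\le\delta\le\gamma<2$. A regular solution of type $(\gamma,\delta)$ is a symmetric solution of $(NS)$ on $(0,+\infty)\times\R^3$ such that:
\begin{itemize}
\item for all $T>0$, we have $\vu\in L^\infty((0,T),L^2(\Phi_\gamma dx))$, $\nabla\vu\in L^\infty((0,T),L^2(\Phi_\delta dx))$ and $\Delta\vu\in L^2((0,T),L^2(\Phi_\delta dx))$,
\item $p=(-\Delta)^{-1}\sum_{i,j}\partial_i\partial_j(u_iu_j)$,
\item $\vu(t)$ and $\nabla\vu(t)$ are weakly continuous in these weighted spaces, and strongly continuous at $t=0$.
\end{itemize}
\end{Definition}

Theorem 4 of \cite{FL21} provides such a solution for every symmetric divergence free $\vu_0\in L^2(\Phi_\gamma dx)$ with $\nabla\vu_0\in L^2(\Phi_\delta dx)$. The formula for the pressure is no restriction in this class \cite{FLp}.

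\begin{Theorem}[Case $\delta\le1$.]\label{Thm1}
Let $0\le\delta\le\gamma<2$ and $\delta\le1$. Two regular solutions of type $(\gamma,\delta)$ with the same initial value coincide.
\end{Theorem}

Our main result is that this fails as soon as $\delta>1$, however smooth the datum is.

\begin{Theorem}[Case $\delta>1$.]\label{Thm2}
Let $1<\delta\le\gamma<2$. Let $\vb\in\mathcal C_c^\infty(\R^3)$ be symmetric and divergence free, let $n\in\mathbb N$ and $\eta>0$. There exist a symmetric divergence free $\vu_0\in\mathcal C^\infty(\R^3)$ with
$$\sum_{j\le n}\|\nabla^j(\vu_0-\vb)\|_{L^2(\Phi_\delta dx)}\le\eta,$$
a time $T_*>0$, and a continuum of regular solutions of type $(\gamma,\delta)$ with initial value $\vu_0$, such that:
\begin{itemize}
\item they are pairwise distinct on $[0,T_*]$,
\item $\vu$ and $p$ are $\mathcal C^\infty$ on $[0,T_*]\times\R^3$,
\item every derivative $\partial_t^i\nabla^j\vu$ belongs to $L^\infty((0,T_*),L^2(\Phi_\delta dx))$.
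\end{itemize}
\end{Theorem}

On $[0,T_*]$, each of these solutions is a limit of classical solutions whose data belong to $\mathcal C_c^\infty$ and converge to $\vu_0$ in all the weighted Sobolev norms. Approximation by classical solutions therefore does not select one of them.

If the radii of the rings tend to zero instead of infinity, the total energy is finite.

\begin{Theorem}[Finite energy, no swirl.]\label{Thm3}
Let $\vb$ and $\eta$ be as above, and let $0\le\alpha<1/2$. There exist a symmetric divergence free $\vu_0\in\mathcal C^\infty(\R^3)$ with $\|\vu_0-\vb\|_{H^\alpha}\le\eta$, and a continuum of symmetric solutions of $(NS)$ with initial value $\vu_0$, such that:
\begin{itemize}
\item $\vu$ and $p=(-\Delta)^{-1}\sum\partial_i\partial_j(u_iu_j)$ are $\mathcal C^\infty$ on $[0,+\infty)\times\R^3$,
\item $\vu\in\mathcal C([0,+\infty),L^2)$, and $\|\vu(t)\|_2^2+2\int_0^t\|\nabla\vu\|_2^2\,ds=\|\vu_0\|_2^2$ for all $t$,
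\item every derivative $\partial_t^i\nabla^j\vu$ belongs to $L^\infty((0,T),L^2((1+|x|)^{-\gamma}dx))$, for all $T>0$ and $\gamma>0$.
\end{itemize}
\end{Theorem}

Thus, in Ladyzhenskaya's theorem, $H^1$ cannot be replaced by $\mathcal C^\infty\cap L^2$. Tao proved that smooth finite energy solutions are unique for smooth $H^1$ data, and conjectured the same for smooth data of finite energy (see Corollary 11.4 of \cite{Tao} and the remark which follows it). By Theorem \ref{Thm3}, this is false even for flows without swirl. We stress that our data are unbounded at infinity, and that no singularity forms at positive times.

\section{Some lemmas on weights.}

We write $\jp x=1+|x|$ and $\vv\odot\vw=\vv\otimes\vw+\vw\otimes\vv$. On a given time interval, we put
$$\cB[\bF](t)=-\int^t e^{(t-s)\Delta}\,\bP\,\nabla\cdot\bF(s)\,ds,$$
where the integral starts at the initial time and $\bP$ is the Leray projection. The kernel $\cK_d$ of $e^{t\Delta}\bP\nabla\cdot$ on $\R^d$ satisfies (see \cite{LR16})
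\begin{equation}\label{oseen}
|\nabla^j\cK_d(t,x)|\le C_j(\sqrt t+|x|)^{-d-1-j}.
\end{equation}
The heat kernel satisfies the same bounds with an extra factor $\sqrt t$. Moreover,
\begin{equation}\label{far}
\cK_3(t,x)=\nabla^3\frac1{4\pi|x|}+O(e^{-|x|^2/8})\qquad\text{for }t\le1\le|x|.
\end{equation}
We use Ladyzhenskaya's theorem in the following form \cite{La68,UY68,LMNP}: a symmetric divergence free datum in $H^2$ has a unique global strong solution, which is symmetric, and whose $H^2$ norm on $[0,T]$ is bounded in terms of $T$ and of a bound for $\|\vu_0\|_{H^2}$.

\begin{Lemma}\label{cubes}
Let $\delta\le1$ and $\gamma<2$. Let $\vu$ be symmetric, with $\|\vu\|_{L^2(\Phi_\gamma dx)}+\|\nabla\vu\|_{L^2(\Phi_\delta dx)}\le1$. If $Q$ is a unit cube at distance $r_Q$ from the axis, then
$$\|\nabla\vu\|_{L^2(Q)}\le C,\qquad\|\vu\|_{H^1(Q)}\le C\log(2+r_Q).$$
\end{Lemma}

\pv Rotating $Q$ around the axis gives about $1+r_Q$ copies with bounded overlap. This proves the first bound. For the second one we may assume $r_Q\ge10$. As a function of $(r,z)$, $|\vu|$ has its gradient bounded in $L^2(\{r>1\},dr\,dz)$. Consider discs of the $(r,z)$ plane centered at a point of $Q$. By the Poincar\'e inequality, the mean value of $|\vu|$ changes by $O(1)$ when the radius is doubled. On the disc of radius $r_Q/2$ it is $O(r_Q^{(\gamma-3)/2})$. \Endproof

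\begin{Lemma}\label{weights}
Consider weights of the form $\sw=\nu*(\rho+|\cdot|)^{-4}$ on $\R^3$, where $\nu$ is a positive measure and $\sw$ is finite.

a) If $t\le\rho^2$ and $|\vf|,|\bF|\le\sw$, then $|e^{t\Delta}\vf|\le C\sw$ and $|e^{t\Delta}\bP\nabla\cdot\bF|\le Ct^{-1/2}\sw$, with an absolute constant $C$.

b) Let $\rho=1$, and let $\sw_1\le\sw_2\le\cdots$ satisfy $\sw_n^2\le C_n\sw_{n+1}$. Let $\vu=e^{t\Delta}\vu_0+\cB[\vu\otimes\vu]$ on $[0,T]$, $T\le1$, with $|\vu|\le C_0\sw_1$ and $|\nabla^n\vu_0|\le C_n\sw_{n+1}$ for all $n\ge0$. Then $|\partial_t^i\nabla^j\vu|\le C\sw_n$, where $n$ depends only on $i,j$, and $C$ only on $i,j$ and on the constants $C_0,C_1,\dots$
\end{Lemma}

\pv a) By (\ref{oseen}) and superposition, it is enough to check that
$$\int(\sqrt t+|x-x'|)^{-4}(\rho+|x'|)^{-4}dx'\le Ct^{-1/2}(\rho+|x|)^{-4}.$$
This is clear if $|x|\le\rho$. Otherwise, split the integral at $|x'|=|x|/2$.

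b) Let $\|f\|_{s,\sw}=\sup_x\|f\|_{\mathcal C^s(B(x,1))}/\sw(x)$. The same computation gives
$$\|e^{t\Delta}\bP\nabla\cdot\bF\|_{s+1/2,\sw}\le Ct^{-3/4}\|\bF\|_{s,\sw},\qquad \|\bP\nabla\cdot\bF\|_{s,\sw}\le C\|\bF\|_{s+2,\sw}.$$
By the first inequality and induction on $n$, $\|\vu(t)\|_{n/2,\sw_{n+1}}$ is bounded. The second one and the equation give the time derivatives. \Endproof

The last lemma compares a thin ring with its cross-section. Given $R>0$, we use the meridian coordinates $y=(r-R,z)$. A symmetric field is identified with the planar field $(v_r,v_z)(y)$, extended by $0$ to $y_1\le-R$. Conversely, a planar field defines a symmetric one by restriction. We do the same for tensors built on $\ve_r,\ve_z$. Planar operators carry an exponent $0$.

\begin{Lemma}\label{compare}
With these conventions, for the uniform norm on the plane,
\begin{align*}
\|e^{t\Delta}\bP\nabla\cdot\bF-(e^{t\Delta}\bP\nabla\cdot)^0\,\bF\|_\infty&\le CR^{-1/2}t^{-1/4}\|\bF\|_\infty+Ct^{-1/2}\|\bF\|_{L^\infty(|y|>R/2)},\\
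\|e^{t\Delta}\vf-(e^{t\Delta})^0\,\vf\|_\infty&\le CR^{-1/2}t^{1/4}\|\vf\|_\infty+C\|\vf\|_{L^\infty(|y|>R/2)}.
\end{align*}
\end{Lemma}

\pv By (\ref{oseen}), we may assume that $\bF$ is supported in $|y|\le R/2$. Both operators have kernels with respect to $dy'$. At $x=(r,0,z)$, the first kernel is obtained by integrating $\cK_3$, in the rotating frame, along the circle $\varsigma\mapsto(r'\cos(\varsigma/r'),r'\sin(\varsigma/r'),z')$. The second is obtained by integrating along the tangent $\varsigma\mapsto(r',\varsigma,z')$.

Let $d=\sqrt t+|y-y'|$. If $d\ge R/4$, which includes the case $y_1\le-R$, both kernels are $O(d^{-3})$. Let $d\le R/4$. For $|\varsigma|\le cR$, the two points differ by $O(\varsigma^2/R)$ and the two frames by $O(|\varsigma|/R)$, so that the integrands differ by $O(R^{-1}(d+|\varsigma|)^{-3})$. The other values of $\varsigma$ contribute $O(R^{-3})$. In all cases the kernels differ by $O(R^{-1/2}d^{-5/2})$, and we integrate in $y'$. The heat kernel is treated in the same way. \Endproof

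\section{Proof of Theorem \ref{Thm1} (the case $\delta\le1$)}

Let $\vw=\vu'-\vu$ be the difference of two solutions, and let $q$ be the difference of the pressures. We work on a bounded time interval, and put $N_0=\|\sqrt{\Phi_\gamma}\,\vw\|_2$ and $N_1=\|\sqrt{\Phi_\gamma}\,\vw\|_{H^1}$. Let $\gamma'=1+\gamma/2\in(\gamma,2)$. We apply Lemma \ref{cubes} and the inequality $\|f\|_{L^4(Q)}\le C\|f\|_{L^2(Q)}^{1/4}\|f\|_{H^1(Q)}^{3/4}$ on each cube of a unit grid. Summing over the cubes, we get
$$\int|\nabla\vu||\vw|^2\Phi_\gamma\,dx\le CN_0^{1/2}N_1^{3/2},\qquad\big\|(|\vu|+|\vu'|)\,|\vw|\big\|_{L^2(\Phi_{\gamma'}dx)}\le CN_1.$$
Since $\Phi_{\gamma'}$ belongs to the Muckenhoupt class $\mathcal A_2$, we also have $\|q\|_{L^2(\Phi_{\gamma'}dx)}\le CN_1$. Hence
\begin{equation}\label{flux}
\int\big(|\vw||\nabla\vw|+|\vu'||\vw|^2+|q||\vw|\big)\Phi_{\gamma+1}\,dx\le CN_0N_1 .
\end{equation}
As $\vu,\vu'\in L^\infty H^1_{\rm loc}$, we may multiply
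$$\partial_t\vw=\Delta\vw-(\vu'\cdot\nabla)\vw-(\vw\cdot\nabla)\vu-\nabla q$$
by $\vw\,\Phi_\gamma\,\chi(\epsilon x)$, where $\chi$ is a cut-off function. The gradient of $\Phi_\gamma\chi(\epsilon x)$ is bounded by $C\Phi_{\gamma+1}$, uniformly for $\epsilon\le1$. Using (\ref{flux}) and letting $\epsilon\to0$, we find
$$N_0(t)^2+\int_0^tN_1^2\,ds\le C\int_0^t\big(N_0N_1+N_0^{1/2}N_1^{3/2}\big)\,ds .$$
Young's inequality and Gr\"onwall's lemma give $\vw=0$. \Endproof

\section{The planar vortex.}

In this section we work in $\R^2$. Let $\vU(y)=y^\perp e^{-|y|^2/4}$, so that $\bu=t^{-3/2}\vU(y/\sqrt t)$. The field $\bu$ solves the heat equation, and $\bP\nabla\cdot(\bu\otimes\bu)=0$. The linearized equation is
\begin{equation}\label{lin}
\partial_t\vw=\Delta\vw-\bP\nabla\cdot(\bu\odot\vw).
\end{equation}
With $\vw(t,y)=t^{-1/2}\vW(\tau,y/\sqrt t)$ and $\tau=-1/t$, it becomes
\begin{equation}\label{sim}
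\partial_\tau\vW=\cL\vW+\frac1{|\tau|}\Big(\Delta+\frac12y\cdot\nabla+\frac12\Big)\vW,\qquad\cL\vW=-\bP\nabla\cdot(\vU\odot\vW).
\end{equation}
Let $\cH$ be the space of divergence free fields in $H^1(\R^2)$, with $\|\vW\|^2=\|\vW\|_2^2+\|\curl\vW\|_2^2$, and let $\bar\omega=\curl\vU$. The balances of energy and enstrophy give
\begin{equation}\label{energy}
\frac d{d\tau}\|\vW\|^2\le\mathsf q(\vW)+\frac{\|\vW\|^2}{|\tau|},
\end{equation}
where
$$\mathsf q(\vW)=-2\int((\vW\cdot\nabla)\vU)\cdot\vW\,dy-2\int(\vW\cdot\nabla\bar\omega)\curl\vW\,dy .$$
For the linearized Euler group $e^{\tau\cL}$ we have $\frac d{d\tau}\|\vW\|^2=\mathsf q(\vW)$. By Rellich's theorem, $\mathsf q$ is weakly sequentially continuous on $\cH$.

\subsection{The unstable mode.}

\begin{Proposition}\label{spec}
There exist $\Lambda\in\mathbb C$, with $\lambda=\re\Lambda>0$ and $\im\Lambda\ne0$, and smooth complex divergence free fields $\phi,\phi^*$, with $|\nabla^j\phi|+|\nabla^j\phi^*|\le C_j\jp y^{-3-j}$, such that the functional $a(\vW)=\int\vW\cdot\phi^*dy$ has the following properties.

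a) $\cL\phi=\Lambda\phi$ and $a(\cL\vW)=\Lambda a(\vW)$. The operator $\Pi\vW=\re(a(\vW)\phi)$ is a projection of rank two, and $\|e^{\tau\cL}(1-\Pi)\|\le C_\mu e^{\mu\tau}$ for all $\mu>0$ and $\tau\ge0$.

b) The number $c_1=\int(2U_2\phi_2-U_1\phi_1)\,dy$ is not zero.

c) If $\mathbf F=3\vU-3\,\bP\nabla\cdot(\vU\odot y_2\ve_2)$, then $a(\mathbf F)\ne0$.
\end{Proposition}

\pv We count the eigenvalues with an indefinite conserved form, in the spirit of \cite{LZ}.

\emph{Step 1: reduction.} The operator $(e^{\cL})^*e^{\cL}-1$ is compact, since its quadratic form is $\int_0^1\mathsf q(e^{\tau\cL}\vW)d\tau$. Hence the spectrum of $e^{\cL}$ outside the closed unit disc consists of isolated eigenvalues of finite multiplicity. The corresponding spectral subspaces are spanned by generalized eigenvectors of $\cL$, for eigenvalues with positive real part. These may be taken with vorticity $\omega(\varrho)e^{in\theta}$, in polar coordinates $(\varrho,\theta)$. As $\cL$ is real and vanishes on the mode $n=0$, we consider $n\ge1$.

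Let $\xi=\varrho^2/4$, $\Omega=e^{-\xi}$ and $c_*=e^{-2}$. We have
$$\frac{\bar\omega'}\varrho=(\xi-2)e^{-\xi}=-K\,(\Omega-c_*),\qquad K=\frac{\xi-2}{e^{\xi-2}-1}.$$
From $1\le x^{-1}\sinh x\le e^{x^2/6}$ we get
\begin{equation}\label{K}
e^{1-\xi/2-(\xi-2)^2/24}\le K\le e^{1-\xi/2}.
\end{equation}
The stream function is $\psi e^{in\theta}$, where $\psi=\mathcal G_n\omega$ and $\mathcal G_n$ has the kernel $\frac1{2n}\min(\varrho/\varrho',\varrho'/\varrho)^n$ with respect to $\varrho'd\varrho'$. The operator $\cL$ acts by $\omega\mapsto-in(\Omega\omega-K(\Omega-c_*)\psi)$. An eigenvalue $-inc$ has positive real part when $\im c>0$, and the eigenvalue equation is
\begin{equation}\label{ray}
(\Omega-c)\,\omega=K(\Omega-c_*)\,\psi .
\end{equation}
For such $c$, generalized eigenvectors have the form $\omega=\sqrt Kf$ with $f\in L^2(\varrho\,d\varrho)$. They correspond to those of
$$\mathcal M_n=c_*+(\Omega-c_*)(1-\mathcal T_n),\qquad\mathcal T_n=\sqrt K\,\mathcal G_n\sqrt K,$$
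for the eigenvalue $c$. The operator $\mathcal T_n$ is positive and compact, and $\mathcal M_n$ is symmetric for the form $[f,f']=((1-\mathcal T_n)f,f')$. Therefore this form vanishes identically on the sum of the generalized eigenspaces with $\im c>0$.

\emph{Step 2: signature of the form.} By the min-max principle, $\mathcal T_n$ has as many eigenvalues $>1$ (respectively $\ge1$) as the form
$$Q_n(\psi)=\int_0^\infty\Big(|\psi'|^2+\frac{n^2}{\varrho^2}|\psi|^2-K|\psi|^2\Big)\varrho\,d\varrho$$
has negative (respectively non-positive) directions. By (\ref{K}), $\varrho^2K\le4\xi e^{1-\xi/2}\le8$. For $n\ge3$ the form is thus positive definite, and there is no unstable eigenvalue.

For every $c$, the function $\psi_c=\varrho(\Omega-c)$ solves the differential equation (\ref{ray}) with $n=1$. In particular $\psi_{c_*}$ solves the Euler--Lagrange equation of $Q_1$, and its only positive zero is $\varrho_*=\sqrt8$. Hence
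$$Q_1(\psi)=\int\psi_{c_*}^2\,|(\psi/\psi_{c_*})'|^2\varrho\,d\varrho\ge0\qquad\text{if }\psi(\varrho_*)=0,$$
and $Q_2$ is positive definite on a hyperplane. On the other hand, for $\psi=\xi e^{-\xi/2}$,
$$\frac12Q_2(\psi)=\int_0^\infty\Big(\xi(\partial_\xi\psi)^2+\frac{\psi^2}\xi-K\psi^2\Big)d\xi=\frac32-\int_0^\infty K\xi^2e^{-\xi}d\xi .$$
The measure $\xi^2e^{-3\xi/2}d\xi$ has mass $16/27$, mean $2$ and variance $4/3$. By (\ref{K}) and Jensen's inequality, the last integral is at least
$$\frac{16e}{27}\,e^{-1/18}>\frac{16}{10}\cdot\frac{17}{18}>\frac32 .$$
So, for $n=2$, the form $[\cdot,\cdot]$ is non-degenerate and has exactly one negative square.

\emph{Step 3: the modes $n=1$ and $n=2$.} Following Howard \cite{Ho}, we write an eigenfunction as $\psi=\psi_ch$. Then
$$(\varrho\psi_c^2h')'=(n^2-1)\varrho^{-1}\psi_c^2h .$$
Let $n=1$ and $\im c>0$. The constant $\varrho\psi_c^2h'=\varrho(\psi'\psi_c-\psi\psi_c')$ vanishes at the origin, so that $\psi$ is a multiple of $\psi_c$. As $\psi_c$ does not decay, $\psi=0$.

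Let $n=2$, and let $c$ be any eigenvalue of $\mathcal M_2$. Then $c\ne c_*$, since $1-\mathcal T_2$ is injective. The function $\psi$ is $\mathcal C^1$, with $|\psi|+\varrho|\psi'|\le C\min(\varrho,\varrho^{-2})$. If $\Omega-c$ vanishes at some $\varrho_c>0$, then (\ref{ray}) and $\omega\in L^2$ force $\psi(\varrho_c)=0$. The boundary term $\varrho\psi_c^2h'\bar h$ is bounded by $\varrho|\psi\psi'|+\varrho|\psi|^2|\psi_c'/\psi_c|$, and hence vanishes at $0$, at $\infty$ and at $\varrho_c$. Thus
$$\int_0^\infty(\Omega-c)^2\big(\varrho^3|h'|^2+3\varrho|h|^2\big)d\varrho=0 .$$
It follows that $c$ is not real. The imaginary part of this identity then gives $0<\re c<1$.

Pontryagin's theorem \cite{Po} states that a bounded self-adjoint operator on a Pontryagin space with one negative square has an eigenvector $f$ with $[f,f]\le0$. So $\mathcal M_2$ has an eigenvalue $c$, and we may take $\im c>0$ because $\mathcal M_2$ is real. A subspace on which $[\cdot,\cdot]$ vanishes has dimension at most one. Hence $c$ is the only eigenvalue in the upper half-plane, and it is algebraically simple.

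\emph{Step 4: conclusion.} Let $\Lambda=-2ic$, and let $\phi$ be the field with vorticity $\omega e^{2i\theta}$. By (\ref{ray}), this vorticity is smooth and has Gaussian decay. Let
$$a(\vW)=c_0\int\curl\vW\ \frac{\psi}{\Omega-c}\,e^{-2i\theta}\,dy .$$
An integration by parts defines $\phi^*$, and the decay of $\phi$ and $\phi^*$ follows from the formula for $\mathcal G_2$. Equation (\ref{ray}) and the symmetry of $\mathcal G_2$ give $a(\cL\vW)=\Lambda a(\vW)$. On the spectral complement of $\{\phi,\bar\phi\}$, the spectral radius of $e^{\cL}$ is at most $1$. So $a$ vanishes on this complement, as well as on $\bar\phi$, and we may choose $c_0$ such that $a(\phi)=2$. This proves a).

The moment $\int_0^\infty\omega\varrho^3d\varrho$ is not zero. Otherwise
$$\psi(\varrho)=\frac14\int_\varrho^\infty\Big(\frac{\varrho^2}{\varrho'^2}-\frac{\varrho'^2}{\varrho^2}\Big)\omega(\varrho')\,\varrho'd\varrho',\qquad|\omega|\le CK|\psi|,$$
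so that $\psi$ vanishes for large $\varrho$, and then everywhere. Now $\int\vU\cdot\phi\,dy=0$ and
$$\Lambda\int y_1y_2\curl\phi\,dy=\int y_1y_2\curl\cL\phi\,dy=2\int(U_1\phi_1-U_2\phi_2)\,dy=-\frac43c_1,$$
which gives b). Writing $y_2\ve_2=\frac12y+\frac12(-y_1,y_2)$, we see that $\curl\mathbf F$ is the sum of a radial function and of $\frac32\varrho\bar\omega'\cos2\theta$. By (\ref{ray}), $a(\mathbf F)$ is a non-zero multiple of the same moment. \Endproof

\subsection{The viscous evolution.}

Let $S(\tau,\tau_1)$ be the propagator of (\ref{sim}) on $\cH$. For a solution $\vW$, we write $a(\tau)=a(\vW(\tau))$. Testing (\ref{sim}) against $\phi^*$, we get
\begin{equation}\label{ode}
|a'-\Lambda a|\le C\|\vW\|/|\tau| .
\end{equation}

\begin{Lemma}\label{dich}
There exist $\tau_0<-1$ and a real two-dimensional space $\cU$ of solutions of (\ref{sim}) on $(-\infty,0)$, mapped isomorphically onto $\mathbb C$ by $\vW\mapsto a(\tau_0)$, with the following properties.

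a) Uniformly for $\vW\in\cU$, we have $\|\vW(\tau)\|\le C|a(\tau)|$ for $\tau\le\tau_0$, and $\vW(\tau)=\re(a(\tau)\phi)+o(|a(\tau)|)$ as $\tau\to-\infty$.

b) Let $\tau_1\le\tau_0$ and $\vf\in\cH$, and let $\vW\in\cU$ be defined by $a(\vW(\tau_0))=a(S(\tau_0,\tau_1)\vf)$. Then, for every $\mu>0$,
$$\|S(\tau,\tau_1)\vf-\vW(\tau)\|\le C_\mu e^{\mu(\tau-\tau_1)}\|\vf\|\qquad(\tau_1\le\tau\le\tau_0),$$
and $a(\vW(\tau_1))=a(\vf)+o(1)\|\vf\|$ as $\tau_1\to-\infty$.
\end{Lemma}

\pv Let $\tau_n\to-\infty$, $\vf_n\rightharpoonup\vf$ and $h>0$. By (\ref{energy}), the solutions $S(\tau_n+\cdot,\tau_n)\vf_n$ are bounded on $[0,h]$. At each time they converge weakly to the unique solution of the inviscid equation with datum $\vf$. We subtract the inviscid identity from (\ref{energy}) and use the weak continuity of $\mathsf q$. This gives
\begin{equation}\label{limsup}
\limsup\|S(\tau_n+h,\tau_n)\vf_n-e^{h\cL}\vf\|\le\limsup\|\vf_n-\vf\| .
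\end{equation}
Given $\mu\in(0,\lambda/4]$, we choose $h$ such that $\|1-\Pi\|\,(\|e^{h\cL}(1-\Pi)\|+2)<e^{\mu h}$. For a solution $\vW$, let $\alpha=|a(\vW)|$ and $\beta=\|(1-\Pi)\vW\|$. By (\ref{ode}), and by (\ref{limsup}) applied in the kernel and in the range of $\Pi$, we have for $\tau$ near $-\infty$
\begin{equation}\label{step}
\begin{split}
\alpha(\tau+h)&\ge e^{\lambda h}\alpha(\tau)-o(1)\big(\alpha(\tau)+\beta(\tau)\big),\\
\beta(\tau+h)&\le e^{\mu h}\beta(\tau)+o(1)\,\alpha(\tau).
\end{split}
\end{equation}
Hence, for each $\epsilon\in(0,1]$, there exists $\tau_{\mu,\epsilon}$ such that for $\tau\le\tau_{\mu,\epsilon}$:
\begin{itemize}
\item[(i)] if $\alpha\ge\epsilon\beta$ at time $\tau$, the same holds at time $\tau+h$, and $\alpha(\tau+h)\ge e^{3\lambda h/4}\alpha(\tau)$;
\item[(ii)] if $\alpha\le\epsilon\beta$ at time $\tau$, then $\beta(\tau+h)\le e^{2\mu h}\beta(\tau)$.
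\end{itemize}
We also recall that $S$ is uniformly bounded over intervals of bounded length in $(-\infty,-1]$.

We first take $\mu=\lambda/4$, $\epsilon=1$ and $\tau_0\le\tau_{\mu,1}$. The solutions which start in the range of $\Pi$ at time $\tau_0-nh$ satisfy $\beta\le\alpha$ at the later times of the grid $\tau_0-h\mathbb N$. They form a plane, on which $a(\tau_0)$ is an isomorphism. Taking weak limits as $n\to\infty$, we obtain a plane $\cU$ with the same two properties. By (i), its elements satisfy $\|\vW(\tau)\|\le Ce^{-3\lambda(\tau'-\tau)/4}\|\vW(\tau')\|$ for $\tau\le\tau'\le\tau_0$. Iterating the second inequality of (\ref{step}) backwards from any time $\tau$, we get $\beta(\tau)=o(\|\vW(\tau)\|)$. This proves a), after decreasing $\tau_0$ by a multiple of $h$.

In b), let $\vW'=S(\cdot,\tau_1)\vf-\vW$. Since $a(\vW'(\tau_0))=0$, (i) shows that $\alpha\le\beta$ on the grid for $\vW'$. By (ii),
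$$\|\vW'(\tau')\|\le Ce^{\lambda(\tau'-\tau)/2}\|\vW'(\tau)\|\qquad(\tau_1\le\tau\le\tau'\le\tau_0).$$
Now let $\mu$ and $\epsilon$ be arbitrary. Over long intervals, this bound is incompatible with the growth in (i). Hence $\alpha\le\epsilon\beta$ for $\vW'$ at all times less than some $\tau'_{\mu,\epsilon}$, which depends neither on $\tau_1$ nor on $\vf$. Therefore $\|\vW'(\tau)\|\le C_\mu e^{2\mu(\tau-\tau_1)}\|\vW'(\tau_1)\|$ by (ii), and $a(\vW'(\tau_1))=o(\|\vW'(\tau_1)\|)$. By a),
$$\|\vW'(\tau_1)\|\le\|\vf\|+C|a(\vf)|+C|a(\vW'(\tau_1))|,$$
so that $\|\vW'(\tau_1)\|\le C\|\vf\|$ for $\tau_1$ near $-\infty$. For bounded $\tau_1$ this is obvious. \Endproof

We view the elements of $\cU$ also as solutions $\vw$ of (\ref{lin}) on $(0,+\infty)$, and we put $|\vw|_\cU=|a(\tau_0)|$ and $t_0=-1/\tau_0<1$. By (\ref{ode}), for these solutions and $\tau\le\tau_0$,
\begin{equation}\label{slow}
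a(\tau)=e^{\Lambda\tau}\tilde a(\tau),\qquad|\tilde a'|\le C|\tilde a|/|\tau| .
\end{equation}
After the time $t_0$ the propagator of (\ref{lin}) is uniformly bounded on $\cH$, since $\|\nabla\bu\|_\infty+\|\nabla^2\bu\|_\infty$ is integrable on $(t_0,+\infty)$.

\subsection{The emitted signal.}

The function $\sigma_\vw$ below is the signal which a ring sends to its neighbour. The point of the lemma is that it excites the neighbour whatever the phase of $\vw$ is.

\begin{Lemma}\label{signal}
For $\vw\in\cU$, let $\sigma_\vw(t)=\int_0^t\!\int(2\bar u_2w_2-\bar u_1w_1)\,dy\,ds$. Then $|\sigma_\vw(t)|\le Ct\,|\vw|_\cU$, and there exist $\kappa\ge1$ and $c>0$ such that
$$\Big|\int_0^\infty e^{-\Lambda s}\sigma_\vw(s/\kappa)\,ds\Big|\ge c\,|\vw|_\cU\qquad\text{for all }\vw\in\cU.$$
\end{Lemma}

\pv By Lemma \ref{dich}, $t\sigma_\vw'(t)=\frac12(c_1a+\overline{c_1a})+o(|a|)$ as $t\to0$, and $|\sigma_\vw'|\le C|\vw|_\cU$ for all $t$. The integral equals $\Lambda^{-1}\int_0^\infty e^{-\Lambda\kappa t}\sigma_\vw'(t)\,dt$. We put $\kappa=n^4$ and $t=n^{-2}e^{x/n}$, and let $n\to\infty$. By (\ref{slow}), the ratio $\tilde a(\tau)/\tilde a(-n^2)$ is bounded by $e^{C|x|/n}$ and tends to $1$. We have
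$$e^{-\Lambda\kappa t}e^{\Lambda\tau}=e^{-2\Lambda n^2\cosh(x/n)},\qquad 2n^2(\cosh(x/n)-1)\ge x^2 .$$
By dominated convergence, the term containing $a$ contributes
$$\frac{c_1}{2n\Lambda}\,\tilde a(-n^2)\,e^{-2\Lambda n^2}\Big(\int_\R e^{-\Lambda x^2}dx+o(1)\Big),$$
and the term $o(|a|)$ is negligible in comparison. In the term containing $\bar a$, the exponential has the same modulus, but its phase is $-2\im\Lambda\ n^2\sinh(x/n)=-2nx\im\Lambda+o(1)$. As $\im\Lambda\ne0$, this term is negligible by the Riemann--Lebesgue lemma. So is the contribution $O(e^{-\lambda t_0n^4})|\vw|_\cU$ of the times $t\ge t_0$. All this is uniform in $\vw$, and $\int e^{-\Lambda x^2}dx=\sqrt{\pi/\Lambda}\ne0$. We fix $n$ large. \Endproof

\subsection{Estimates in the uniform norm.}

Let $A$ be large, and let
$$I=[1/A,A],\qquad g(t)=e^{\lambda(A-1/t)},\qquad G=e^{\lambda A}.$$
On $L^\infty(I\times\R^2)$ we consider the Volterra operator $\cN^0\vw=\cB^0[\bu\odot\vw]$ and $\cR^0=(1-\cN^0)^{-1}$. We fix a complex divergence free field $\varphi\in\mathcal C_c^\infty$, so close to $\phi$ that $|a(\re(\zeta\varphi))-\zeta|\le|\zeta|/2$ for $\zeta\in\mathbb C$, and we put
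$$\varphi_\zeta(y)=\sqrt A\,\re(\zeta\varphi)(\sqrt A\,y),\qquad\cC^0\zeta=(e^{(t-1/A)\Delta})^0\varphi_\zeta .$$
Part c) of the next lemma says that the instability can be switched off by a correction $\varphi_\zeta$ of the initial value.

\begin{Lemma}\label{planar}
There exists $\ell=\ell(A)=e^{o(A)}$ such that, for large $A$:

a) $\|\cR^0\vf/g\|_\infty\le\ell\,\|\vf/g\|_\infty$.

b) For $\zeta\in\mathbb C$ there exists $\vw_\zeta\in\cU$ with $\|\cR^0\cC^0\zeta-\vw_\zeta\|_\infty\le\ell|\zeta|$ and $\ell^{-1}G|\zeta|\le|\vw_\zeta|_\cU\le\ell G|\zeta|$. Moreover $\ell^{-1}|\vw|_\cU\le\|\vw(t_0)\|_\infty\le\|\vw\|_{L^\infty(I\times\R^2)}\le\ell|\vw|_\cU$ on $\cU$.

c) There is a real-linear map $\vf\mapsto\zeta^0(\vf)$ with $\|\cR^0(\vf+\cC^0\zeta^0(\vf))\|_\infty+|\zeta^0(\vf)|\le\ell\|\vf\|_\infty$.
\end{Lemma}

\pv On $I$, the change of variables from (\ref{lin}) to (\ref{sim}) costs only powers of $A$. By (\ref{oseen}) and $\cH\subset L^4$, we have
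\begin{equation}\label{sup}
\|\cN^0\vw(t)\|_\infty\le A^C\sup_{s\le t}\|\vw(s)\| .
\end{equation}
In the same way, $\|\vw(t)\|_\infty\le A^C\sup_{t/2\le s\le t}\|\vw(s)\|$ for $\vw\in\cU$ and $t\in I$. Conversely, $|\vw|_\cU\le C\|\vw(t_0)\|_\infty$ because $\phi^*\in L^1$.

Let $\vw_\zeta$ be given by Lemma \ref{dich} b), with $\tau_1=-A$ and datum $\re(\zeta\varphi)$. Its amplitude satisfies $|a(-A)-\zeta|\le\frac34|\zeta|$, so that $\zeta\mapsto\vw_\zeta$ is an isomorphism onto $\cU$. Since $\inf_\mu C_\mu e^{\mu A}=e^{o(A)}$, b) follows from (\ref{slow}) and (\ref{sup}).

Next we write $\cR^0\vf=\vf+\cN^0\vf+(\cN^0)^2\vf+\vw$. The field $\vw$ solves (\ref{lin}) with zero datum and with the force $\mathbf h=-\bP\nabla\cdot(\bu\odot(\cN^0)^2\vf)$. The operator $\cB^0$ maps $L^2(I,H^j)$ to $L^2(I,H^{j+1})$ with norm at most $A^C$, and $\bu$ is smooth and localized. Hence
$$\int_{1/A}^t\|\mathbf h(s)\|\,ds\le A^C\sup_{s\le t}\|\vf(s)\|_\infty .$$
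An integration by parts gives $\int_I\|\mathbf h\|g^{-1}ds\le A^C\|\vf/g\|_\infty$. By Lemma \ref{dich} and (\ref{slow}), the propagator from $s$ to $t$ has norm at most $A^Cg(t)/g(s)$. Duhamel's formula and (\ref{sup}) give a).

Applying Lemma \ref{dich} b) to $\mathbf h(s)$ for $s\le t_0$, we also get $\vw=\vw_*+\vw'$, with $\vw_*\in\cU$ and $\sup_I\|\vw'\|\le e^{o(A)}\|\vf\|_\infty$. The same bound holds for $\vw_*(1/A)=-\vw'(1/A)$. Since
$$\vw'=(\cN^0)^3\vf-(e^{(t-1/A)\Delta})^0\vw_*(1/A)+\cN^0\vw',$$
it holds for $\|\vw'\|_\infty$ too. We obtain c) by choosing $\zeta$ such that $\vw_\zeta=-\vw_*$. \Endproof

Increasing $\ell$, we may assume that $\ell(A)\ge e^{\sqrt A}$ and that $A^{-1}\log\ell(A)$ is non-increasing.

\section{The vortex rings.}

\subsection{Choice of the parameters.}

We choose a non-decreasing sequence $M_k\to\infty$, with $M_1=1$ and $M_{k+1}\le M_k+1$, such that $M_k\,k^{-1}\log\ell(k)\to0$. Starting from a small $T_1>0$, we define
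\begin{equation}\label{rec}
A_k=M_k\log(1/T_k),\qquad T_{k+1}=\kappa\,T_k/A_k^2,
\end{equation}
where $\kappa$ is given by Lemma \ref{signal}. Then $k\le\log(1/T_k)\le A_k\le\log^2(1/T_k)$, and
$$\frac{A_{k+1}}{A_k}\to1,\quad A_{k+1}-A_k\to\infty,\quad\log\ell(A_k)=o\Big(\log\frac1{T_k}\Big),\quad\log\frac1{T_k}=o(A_k).$$
We put
$$R_k=\ell(A_k)^{100}\,T_k^{-\sqrt{M_k}}\ \text{ for Theorem \ref{Thm2}},\qquad R_k=\ell(A_k)^{100}\ \text{ for Theorem \ref{Thm3}}.$$
The $k$-th ring will have initial Reynolds number $A_k$, lifetime $T_k$, radius $\rho_k=R_k\sqrt{T_k}$ and center
$$x_k=D_k\ve_z,\qquad D_k=e^{\lambda A_k/100}.$$
Its gain is thus $e^{\lambda A_k}=D_k^{100}$.

The notation $X\lessapprox_kY$ means $X\le D_k^{o(1)}Y$, that is $X\le e^{o(A_k)}Y$, where $o(1)$ depends only on $k$ and tends to $0$ as $k\to\infty$. For instance, $R_k\lessapprox_k1$ and $1/T_k\lessapprox_k1$. In the rest of this section $k$ is large, and we omit it when possible. Note that $A^C\le\ell\le R^{1/100}$ for any fixed $C$.

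\subsection{Construction of one ring.}

We first work with the radius $R$, on the time interval $J=[1/A,1/A+1/T]\supset I$. Let $\Gamma$ be the circle $y=0$ in $\R^3$, and let $m(x)=\int_\Gamma\jp{x-x'}^{-4}dx'$. Then
$$c\jp y^{-4}\le m\le C\min\big(\jp y^{-3},R\jp y^{-4}\big).$$
If $\vf$ is a divergence free planar field, $\frac Rr\vf$ is divergence free in $\R^3$. We put $\cC\zeta=e^{(t-1/A)\Delta}(\frac Rr\varphi_\zeta)$. Let $\chi$ be a radial cut-off function in the plane, equal to $1$ for $|y|\le1/2$ and to $0$ for $|y|\ge1$.

\begin{Proposition}\label{ring}
There exists $\zeta\in\mathbb C$, $|\zeta|\le1$, such that the solution $\vV$ of the Navier--Stokes equations with $\vV(1/A)=\frac Rr(\chi\bu(1/A)+\varphi_\zeta)$ satisfies
\begin{equation}\label{ring1}
|\vV-\bu|\le R^{-2/5}\quad\text{and}\quad|\vV|\le A^Cm\qquad\text{on }I,
\end{equation}
\begin{equation}\label{ring2}
\|\vV(t)\|_\infty\le\frac C{A\sqrt t}\qquad\text{on }J\setminus I .
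\end{equation}
\end{Proposition}

\pv On $I$, the integral equation for $\vV=\bu+\vv$ reads $\vv=\cC^0\zeta+\cN^0\vv+\vf$, with
$$\vf=\vf_0+(\cC-\cC^0)\zeta+(\cB-\cB^0)[\bu\odot\vv]+\cB[\vv\otimes\vv],$$
$$\vf_0=e^{(t-1/A)\Delta}\big(\tfrac Rr\chi\bu(1/A)\big)+\cB[\bu\otimes\bu]-\bu .$$
By Lemma \ref{compare}, the first three terms of $\vf$ are bounded by $A^CR^{-1/2}(1+|\zeta|+\|\vv\|_\infty)$; the error due to $\chi$ is $O(e^{-cA})$. By Lemma \ref{planar} c), the map
$$(\vv,\zeta)\mapsto\big(\cR^0(\vf+\cC^0\zeta^0(\vf)),\ \zeta^0(\vf)\big)$$
is a contraction of the ball $\|\vv\|_\infty+|\zeta|\le R^{-2/5}$. Its fixed point gives a bounded mild solution, which coincides with Ladyzhenskaya's global solution. We have $|\vV|^2\le A^Cm+R^{-2/5}|\vV|$. We insert this in the integral equation, use Lemma \ref{weights} a) with $\rho=\sqrt A$, and iterate. This proves (\ref{ring1}).

From $|\vv|\le\min(R^{-2/5},A^Cm)$ and $\int m^{4/5}dx\le CR$, we deduce that on $I$
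\begin{equation}\label{ring3}
\|\jp y\vv\|_\infty\le A^CR^{-4/15},\qquad\int|\vv|\,dy\le A^CR^{-2/15},\qquad\int|\vv|\,dx\le A^CR^{23/25}.
\end{equation}
Hence $\|\vV(A)\|_\infty\le CA^{-3/2}$ and $\int|\vV(A)|\,dy\le CA^{-1/2}$. The integral of the heat kernel along any circle is at most $C/t$, so that $\|e^{(t-A)\Delta}\vV(A)\|_\infty\le CA^{-1/2}t^{-1}$. The continuous function $N(t)=\sup_{A\le s\le t}\sqrt s\,\|\vV(s)\|_\infty$ thus satisfies $N\le C/A+CN^2\log t$. As $\log t=o(A)$ on $J\setminus I$, we get (\ref{ring2}). \Endproof

The $k$-th ring is the solution
\begin{equation}\label{scale}
\vV_k(t,x)=\frac1{\sqrt{T_k}}\,\vV\Big(\frac1{A_k}+\frac t{T_k},\frac{x-x_k}{\sqrt{T_k}}\Big),\qquad0\le t\le1 .
\end{equation}
Let $\Gamma_k$ be its central circle, of radius $\rho_k$, and let $m_k(x)=\int_{\Gamma_k}\jp{x-x'}^{-4}dx'$. We have $m_k\le C$ and $m_k=D_k^{o(1)}\jp{x-x_k}^{-4}$. By Proposition \ref{ring},
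$$|\vV_k|^2\le T_k^{-C}m_k+CA_k^{-1}t^{-1/2}|\vV_k| .$$
Iterating as before, now with $\rho=1$, we get $|\vV_k|\le T_k^{-C}m_k$. Lemma \ref{weights} b), with $\sw_n=T_k^{-C3^n}m_k$, then gives
\begin{equation}\label{decay}
|\partial_t^i\nabla^j\vV_k|\le C_{ij}T_k^{-C_{ij}}m_k\lessapprox_k\jp{x-x_k}^{-4}.
\end{equation}

\subsection{Emission and reception.}

We return to the variables of Proposition \ref{ring}. On bounded symmetric fields on $J\times\R^3$, let $\cN\vw=\cB[\vV\odot\vw]$ and $\cR=(1-\cN)^{-1}$. The value $\cR\vf(t)$ depends only on the values of $\vf$ before $t$. Let $E$ be the matrix ${\rm diag}(-1,-1,2)$.

\begin{Proposition}\label{block}
a) $\|\cR\vf/g\|_\infty\lessapprox\|\vf/g\|_\infty$.

b) There is a real-linear map $\vf\mapsto\zeta(\vf)$ with $\|\cR(\vf+\cC\zeta(\vf))\|_\infty+|\zeta(\vf)|\lessapprox\|\vf\|_\infty$.

c) (Emission.) Let $\vw=\cR(\vf+\cC\zeta)$ and $N=\sup_{t\le1+1/A}\|\vw(t)\|_\infty$. Let $2\le t'\le A$, and assume that $|\vf|\le D^{-1}N$ for $t\le t'$. Then there exists $\vw_*\in\cU$, with $|\vw_*|_\cU=D^{o(1)}N$, such that, uniformly for $t\le t'$,
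$$\int_{1/A}^t\!\int(\vV\odot\vw):E\ dx\,ds=4\pi R\,\big(\sigma_{\vw_*}(t)+o(1)|\vw_*|_\cU\big).$$

d) (Reception.) For every bounded scalar function $b(t)$, we have $\|\cR\cB[\vV\odot b\,\ve_z]\|_\infty\lessapprox\|b\|_\infty$. Let $\sigma$ be a real function of $s=A-1/t$, supported in $0\le s\le A/2$, such that $|\sigma|\le C_0(1+s)$ and $|\int e^{-\Lambda s}\sigma\,ds|\ge1/C_0$, for a fixed $C_0$. Then
$$G\lessapprox\|\cR\cB[\vV\odot\sigma Ex](t_0)\|_\infty .$$
\end{Proposition}

\pv a), b) By Lemma \ref{compare} and (\ref{ring1}), we have on $I$
$$\|(\cN-\cN^0)\vw(t)\|_\infty\le A^CR^{-2/5}\sup_{s\le t}\|\vw(s)\|_\infty,\qquad\|(\cC-\cC^0)\zeta\|_\infty\le A^CR^{-1/2}|\zeta| .$$
As $g$ is increasing, Lemma \ref{planar} a) and a Neumann series give
\begin{equation}\label{RR}
\|(\cR-\cR^0)\vf/g\|_\infty\le R^{-1/3}\|\vf/g\|_\infty\qquad\text{on }I,
\end{equation}
and hence a) on $I$. Lemma \ref{planar} c) provides a right inverse, of norm at most $\ell$, for the operator $(\vw,\zeta)\mapsto\vw-\cN^0\vw-\cC^0\zeta$. It persists under our perturbation, which proves b) on $I$. For $t>A$, the contribution to $\cN\vw$ of the times in $I$ is at most $A^C\sup_I\|\vw\|_\infty$. The contribution of the later times is an operator of norm $O(1/A)$, by (\ref{ring2}). As $g$ is comparable to $G$ there, a) and b) extend to $J$.

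c) We may assume that $\vf=0$ after $t'$. Let $\zeta'=\zeta-\zeta(\vf)$ and $\vw_*=\vw_{\zeta'}$. By b), $\|\vw-\cR\cC\zeta'\|_\infty\le D^{-1/2}N$. By (\ref{RR}) and Lemma \ref{planar} b), $\|\cR\cC\zeta'-\vw_*\|_\infty\le R^{-1/4}|\vw_*|_\cU$ on $I$. It follows that $(2\ell)^{-1}|\vw_*|_\cU\le N\le2\ell|\vw_*|_\cU$, and that $\|\vw-\vw_*\|_\infty\le2R^{-1/4}|\vw_*|_\cU$ on $I$. Now
$$(\vV\odot\vw):E=2(2V_zw_z-V_rw_r),\qquad dx=2\pi(R+y_1)\,dy .$$
We replace successively $\vV$ by $\bu$ (using (\ref{ring3})), $\vw$ by $\vw_*$, and $R+y_1$ by $R$. The total error is at most $A^C\ell R^{23/25}|\vw_*|_\cU$. Finally, $\sigma_{\vw_*}(1/A)=o(|\vw_*|_\cU)$.

d) Let $\mathcal D\vw=\partial_t\vw-\Delta\vw+\bP\nabla\cdot(\vV\odot\vw)$. Then $\cR\cB[\bF]$ is the bounded mild solution of $\mathcal D\vw=-\bP\nabla\cdot\bF$ with zero datum. The invariance of the Navier--Stokes equations under translations and dilations gives
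$$\mathcal D\,\partial_z\vV=\mathcal D\,\partial_t\vV=0,\qquad\mathcal D\,\mathbf Y=-2\partial_t\vV,\quad\text{where }\mathbf Y=\vV+(x\cdot\nabla)\vV .$$
By (\ref{decay}), these three fields are $\lessapprox1$. The first assertion follows from
$$\cR\cB[\vV\odot b\,\ve_z]=-\Big(\int_{1/A}^tb\Big)\partial_z\vV .$$
Next we write $Ex=-x+3z\ve_z$; only the first term is large on the ring. We have
$$-\nabla\cdot(\vV\odot Ex)=\mathbf Y+3\vV-3\nabla\cdot(\vV\odot z\ve_z).$$
Let $\sigma_1$ and $\sigma_2$ be the first and second primitives of $\sigma$ in $t$ which vanish at $1/A$. Then $\mathcal D(\sigma_1\mathbf Y+2\sigma_2\partial_t\vV)=\sigma\mathbf Y$, so that
$$\cR\cB[\vV\odot\sigma Ex]=\sigma_1\mathbf Y+2\sigma_2\partial_t\vV+\cR\vf,$$
$$\vf=3\int_{1/A}^te^{(t-t')\Delta}\sigma\vV\,dt'+3\,\cB[\sigma\vV\odot z\ve_z].$$
The terms $\sigma_1\mathbf Y$ and $\sigma_2\partial_t\vV$ are $\lessapprox1$. Let $\vf^0$ be defined like $\vf$, with $\bu$ and the planar operators. By Lemma \ref{compare}, (\ref{ring3}), (\ref{RR}) and Lemma \ref{planar} a), we have $\|\cR\vf-\cR^0\vf^0\|_\infty\le R^{-1/5}G$ on $I$.

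In similarity variables, $\cR^0\vf^0$ solves (\ref{sim}) with the force $|\tau|^{-1}\sigma\mathbf F$, where $\tau=-A+s$. We apply Lemma \ref{dich} b) in Duhamel's formula. At time $\tau_0$ the solution equals an element $\vw_*$ of $\cU$, up to an error $e^{o(A)}$ in $\cH$. By (\ref{slow}) and dominated convergence, the amplitude of $\vw_*$ at the initial time is
$$a(-A)=\frac1A\Big(a(\mathbf F)\int e^{-\Lambda s}\sigma\,ds+o(1)\Big).$$
Since $a(\mathbf F)\ne0$, (\ref{slow}) gives $|\vw_*|_\cU\ge A^{-C}G$. Testing against $\phi^*$, we find $\|\cR^0\vf^0(t_0)\|_\infty\ge A^{-C}G$, which dominates all the errors. \Endproof

\section{Proof of Theorems \ref{Thm2} and \ref{Thm3} (the chain of rings)}

\subsection{Finite chains.}

We go back to the variables $(t,x)$ of (\ref{scale}), and we denote by $\cR_k,\cC_k,\zeta_k$ the rescaled operators. The rescaling changes the estimates only by powers of $T_k$, which are $\lessapprox_k1$. The function $g$ becomes
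$$g_k(t)=e^{\lambda s},\qquad s=\frac{A_kt}{t+T_k/A_k}.$$
Let $\|\vf\|_k=\sup_x\jp{x-x_k}^4|\vf(x)|$. By (\ref{decay}) and Lemma \ref{weights} a),
\begin{equation}\label{tail}
\|\cB[\vV_k\odot\vw](t)\|_k\lessapprox_k\sup_{t'\le t}\|\vw(t')\|_\infty,\qquad\|\cC_k\zeta\|_k\lessapprox_k|\zeta| .
\end{equation}
Hence parts a) and b) of Proposition \ref{block} also hold for the norm $\|\cdot\|_k$.

We fix a large $k_0$, and we put $T_*=T_{k_0}$. We add an index $0$ for the solution $\vV_0$ with datum $\vb$. For this index the center is the origin, $D_0=D_{k_0}$, $g_0=1$, $\cC_0=0$, and $\lessapprox_0$ means $\lessapprox_{k_0}$. By Lemma \ref{weights} and Gr\"onwall's lemma, $\|\vV_0\|_0$ and the norm of $\cR_0$ are bounded on $[0,1]$. So (\ref{tail}), a) and b) hold for this index too.

Let $N>k_0$. The indices now run over $\{0,k_0,k_0+1,\dots,N\}$, and no estimate will depend on $N$. The distance between the centers $i$ and $j$ is at least $D_{i\vee j}/2$, where $i\vee j=\max(i,j)$. As $D_{k+1}/D_k\to\infty$ and $k\le A_k$, we have
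\begin{equation}\label{sum}
\sum_{i\ne j}D_i^{o(1)}D_{i\vee j}^{-4}\lessapprox_jD_j^{-4}.
\end{equation}
Let $\chi_{ij}$ be the indicator function of the half-space of points which are closer to the center $j$ than to the center $i$. On $[0,T_*]$, we consider the system
\begin{equation}\label{sys}
\vu_j=e^{t\Delta}\vV_j(0)+\cC_j\zeta^N_j+\cB\Big[\vu_j\otimes\vu_j+\sum_{i\ne j}\chi_{ij}\,\vu_i\odot\vu_j\Big].
\end{equation}
If it is satisfied, then $\sum_j\vu_j$ is the classical solution of $(NS)$ for a symmetric datum in $\mathcal C_c^\infty$.

We choose the numbers $\zeta_j^N$ so that no ring is excited. We write $\vu_j=\vV_j+\vv_j$, and we solve
$$\vv_j=\cR_j(\mathbf h_j+\cC_j\zeta_j(\mathbf h_j)),\qquad\mathbf h_j=\cB\Big[\vv_j\otimes\vv_j+\sum_{i\ne j}\chi_{ij}\,\vu_i\odot\vu_j\Big].$$
We have $\|\chi_{ij}\vu_i\odot\vu_j\|_j\le CD_{i\vee j}^{-4}\|\vu_i\|_i\|\vu_j\|_j$. By (\ref{sum}), on the unit ball of the norm $\max_j\sup_tD_j^3\|\vv_j\|_j$, the size and the Lipschitz constant of $\mathbf h_j$ are $\lessapprox_jD_j^{-4}$. For $k_0$ large we thus have a contraction. This gives a solution of (\ref{sys}) with
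\begin{equation}\label{base}
\sup_t\|\vu_j-\vV_j\|_j+|\zeta_j^N|\le D_j^{-3}.
\end{equation}

\subsection{A priori controls.}

Let $\beta\ge0$. We replace $\zeta_N^N$ by $\zeta_N^N+\beta$ in (\ref{sys}), and we keep the other numbers. Let $(\vu_j')$ be the new solution, and let
$$\vw_j=\vu_j'-\vu_j,\qquad Y_j(t)=\sup_{t'\le t}\|\vw_j(t')\|_j,\qquad P_j=\sum_{i\ne j}D_{i\vee j}^{-4}Y_i .$$
For $j\ge k_0$, let $X_j=Y_j(T_j)$. We call $\beta$ \emph{admissible} if the new solution exists on $[0,T_*]$ and
\begin{equation}\label{adm}
Y_j(T_*)\le D_j^{-3}\qquad\text{for all }j .
\end{equation}
We assume that this is the case. With $\tilde\vu_j=(\vu_j+\vu_j')/2$, we have $\vw_j=\cR_j(\vf_j+1_{j=N}\,\cC_N\beta)$, where
\begin{equation}\label{fj}
\vf_j=\cB\Big[\Big(\tilde\vu_j-\vV_j+\sum_{i\ne j}\chi_{ij}\tilde\vu_i\Big)\odot\vw_j+\sum_{i\ne j}\chi_{ij}\,\tilde\vu_j\odot\vw_i\Big].
\end{equation}
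By (\ref{sum}), (\ref{base}) and (\ref{adm}),
\begin{equation}\label{fbound}
\|\vf_j(t)\|_j\lessapprox_jD_j^{-3}Y_j(t)+P_j(t).
\end{equation}
We apply Proposition \ref{block} a) and absorb the first term. This gives
\begin{equation}\label{early}
\frac{Y_j(t)}{g_j(t)}\lessapprox_j\sup_{t'\le t}\frac{P_j(t')}{g_j(t')}\qquad(j<N).
\end{equation}
After the time $T_j$, the function $g_j$ varies only by a bounded factor, and
$$1_{t>T_j}\vw_j=\cR_j\Big(1_{t>T_j}\big(\vf_j+1_{j=N}\,\cC_N\beta+\cB[1_{t\le T_j}\vV_j\odot\vw_j]\big)\Big).$$
Since $\beta\lessapprox_N\|\vw_N(0)\|_\infty$, we get in the same way
\begin{equation}\label{late}
Y_j(t)\lessapprox_jX_j+P_j(t)\qquad(j\ge k_0,\ 0\le t\le T_*).
\end{equation}

\subsection{Transfer from one ring to the next.}

\begin{Proposition}\label{transfer}
If $k_0$ is large enough and $\beta$ is admissible, then $X_k\ge D_k^{90}X_{k+1}$ for $k_0\le k<N$.
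\end{Proposition}

\pv We argue by downward induction on $k$. We write $D=D_k$ and $X=X_{k+1}$, and we may assume $X>0$. Since $D_{k+1}=D^{1+o(1)}$, the symbols $\lessapprox_k$ and $\lessapprox_{k+1}$ have the same meaning, and we write $\lessapprox$. We work on $[0,T_k]$.

\emph{Step 1: upper bounds.} Let $Z_j=\sup_{t\le T_k}Y_j(t)/g_k(t)$. For $j<k$, (\ref{rec}) gives $g_j(T_k)\le e^{\lambda\kappa}$. We use (\ref{early}) for $j\le k$ and (\ref{late}) for $j>k$. We find
$$Z_j\le\Theta_j\Big(1_{j>k}X_j+\sum_{i\ne j}D_{i\vee j}^{-4}Z_i\Big),$$
where $\Theta_j=D_j^{o(1)}$ may be taken non-decreasing. By (\ref{sum}), $\Theta_j\sum_iD_{i\vee j}^{-4}\le D_j^{-4+o(1)}\le1/2$. For $j\ge k+2$, the induction hypothesis gives $\Theta_jX_j\le\Theta_jD_{j-1}^{-90}X\le D^{-80}X$. Hence $\max_jZ_j\lessapprox X$. We insert this bound in the inequalities with $j\ge k+2$, and then in the maximum of those with $j\le k$. We obtain
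\begin{equation}\label{others}
Y_j(t)\lessapprox D^{-4}g_k(t)X\qquad\text{for all }j\ne k+1 .
\end{equation}
Thus $P_{k+1}\lessapprox D^{-8}g_kX$, and (\ref{late}) gives
\begin{equation}\label{sender}
Y_{k+1}(t)\lessapprox(1+D^{-8}g_k(t))X .
\end{equation}

\emph{Step 2: the signal.} Let $t^*$ be defined by $g_k(t^*)=D^4$, that is $s=A_k/25$. By (\ref{rec}),
$$\frac t{T_{k+1}}=\frac s{\kappa(1-s/A_k)},\qquad\text{so that}\qquad\frac{t^*}{T_{k+1}}=\frac{A_k}{24\kappa}.$$
On $[0,t^*]$ we have $Y_{k+1}\lessapprox X$ and, by (\ref{fbound}), $\|\vf_{k+1}\|_{k+1}\lessapprox D^{-3}X$. Let $\bF=\vV_{k+1}\odot\vw_{k+1}$, so that
\begin{equation}\label{wk1}
\vw_{k+1}=\cB[\bF]+\vf_{k+1}+1_{k+1=N}\,\cC_N\beta .
\end{equation}
This identity and (\ref{tail}) show that $\sup_{t\le T_{k+1}}\|\vw_{k+1}\|_\infty=D^{o(1)}X$. We may therefore apply Proposition \ref{block} c) to the ring $k+1$, up to the time $t^*$. It gives
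$$\Sigma(t):=1_{t\le t^*}\int_0^t\!\int\bF:E\ dx\,dt'=X'\sigma,$$
where $X'=D^{o(1)}X$ is a constant and, for some $\vw_*\in\cU$ with $|\vw_*|_\cU=1$,
$$\sigma=1_{s\le A_k/25}\Big(\sigma_{\vw_*}\Big(\frac1{A_{k+1}}+\frac s{\kappa(1-s/A_k)}\Big)+o(1)\Big).$$
By Lemma \ref{signal} and dominated convergence, $\sigma$ satisfies the assumptions of Proposition \ref{block} d) for the ring $k$, with a constant $C_0$ which does not depend on $k$.

\emph{Step 3: the field near the ring $k$.} Let us call a tensor \emph{negligible} if its uniform norm at time $t$ is $\lessapprox D^{-6}g_k(t)X$. By Proposition \ref{block} a), the image of such a tensor under $\cR_k\cB$ is $\lessapprox D^{94}X$.

Let $\chi=\chi_{k+1,k}$. By (\ref{others}) and (\ref{sender}), the tensor which defines $\vf_k$ in (\ref{fj}) equals $\chi\vV_k\odot\vw_{k+1}$, up to a negligible one. For $t>t^*$ the latter is negligible as well, because $D^{-4}Y_{k+1}\lessapprox D^{-8}g_kX$ there. For $t\le t^*$ we use (\ref{wk1}). On the support of $\chi$, we have $|\vf_{k+1}|\lessapprox D^{-7}X$, and the last term of (\ref{wk1}) is exponentially small. So only $1_{t\le t^*}\chi\vV_k\odot\cB[\bF]$ remains.

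Let $d=D_{k+1}-D_k=D^{1+o(1)}$. For $t\le t^*$ we have $|\bF(x')|\lessapprox X\jp{x'-x_{k+1}}^{-8}$. The part of $\bF$ in $|x'-x_{k+1}|>d/4$ and the part of $\vV_k$ in $|x-x_k|>d/4$ thus give negligible contributions, here and in the formula below. In the remaining region $\chi=1$, and (\ref{far}) gives, with $\cK=\nabla^3\frac1{4\pi|\cdot|}$,
$$\cK_3(t,x-x')=\cK(x_k-x')+(x-x_k)\cdot\nabla\cK(x_k-x_{k+1})+O\big(d^{-6}\jp{x-x_k}^2\jp{x'-x_{k+1}}\big).$$
The remainder is negligible, by (\ref{decay}). The first term produces a vector which does not depend on $x$. By symmetry it has the form $b(t)\ve_z$, and $|b|\lessapprox D^{-4}X$.

For the second term, we note that $\int_0^t\!\int\bF$ is a diagonal matrix whose first two entries are equal. Its contraction with $\nabla^2\frac1{4\pi|x|}$ is $\frac12\Sigma\,\partial_z^2\frac1{4\pi|x|}$. On the axis, at distance $d$ from the origin, the Hessian of $\partial_z^2\frac1{4\pi|x|}$ equals $\frac3{\pi d^5}E$. Altogether, extending $b$ by $0$ after $t^*$, we have
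$$\vw_k=\cR_k\cB[\vV_k\odot b\,\ve_z]-\frac{3X'}{2\pi d^5}\,\cR_k\cB[\vV_k\odot\sigma E(x-x_k)]+O(D^{94+o(1)}X).$$
By Proposition \ref{block} d), the first term is $\lessapprox D^{-4}X$. At the time $(t_0-1/A_k)T_k\le T_k$, the second one has uniform norm at least $D^{95-o(1)}X$. Hence $X_k\ge D^{90}X$. \Endproof

\subsection{Choice of the perturbation.}

The system (\ref{sys}) is a semilinear Volterra equation in a Banach space. Its solution depends continuously on $\beta$, and exists as long as it remains bounded. Large values of $\beta$ violate (\ref{adm}) at $t=0$. Hence there is a maximal interval $[0,\beta_N]$ of admissible values, and for $\beta=\beta_N$ equality holds in (\ref{adm}) for some $j$.

For admissible $\beta$ we have $P_j\le CD_j^{-4}D_{k_0}^{-3}$. By Proposition \ref{transfer}, we also have $X_j\le D_{j-1}^{-90}$ for $j>k_0$. So (\ref{late}), or (\ref{early}) when $j=0$, gives $Y_j(T_*)\lessapprox_jD_j^{-4}$ for all $j\ne k_0$. Equality therefore holds for $j=k_0$.

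Let now $D=D_{k_0}$ and $\beta=\beta_N$. By (\ref{fbound}), $\|\vf_{k_0}\|_{k_0}\le D^{-6+o(1)}$. By (\ref{tail}), there is thus a point where $|\vw_{k_0}|\ge D^{-3-o(1)}$. At this point $\jp{x-x_{k_0}}\le D^{o(1)}$, by (\ref{adm}), and the sum of the other $\vw_j$ is $O(D^{-7})$. So, on the compact set
$$\mathcal S=[0,T_*]\times\{|x-x_{k_0}|\le D\},$$
which does not depend on $N$, the maximum of $|\sum_j\vw_j|$ is at least $D^{-4}$.

Let $\vu^N=\sum_j\vu_j$. By the intermediate value theorem, for every $\epsilon\in[0,D^{-4}]$ there is an admissible $\beta$ such that the solution $\vu^{N,\epsilon}=\sum_j\vu_j'$ satisfies
\begin{equation}\label{gap}
\max_{\mathcal S}|\vu^{N,\epsilon}-\vu^N|=\epsilon .
\end{equation}
The initial values of $\vu^{N,\epsilon}$ and $\vu^N$ differ only near $\Gamma_N$, and $\beta\le D_N^{-2}$.

\subsection{Passage to the limit.}

For a large constant $C$, let
$$\sw_n=\jp x^{-4}+\sum_{k\ge k_0}T_k^{-C3^n}m_k .$$
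These sums converge, since $T_k^{-C3^n}m_k\lessapprox_k\jp{x-x_k}^{-4}$. As $m_k\le C$ and $\sum T_k<\infty$, the Cauchy--Schwarz inequality gives $\sw_n^2\le C_n\sw_{n+1}$. By (\ref{decay}), (\ref{base}) and (\ref{adm}), the solutions $\vu^N$ and $\vu^{N,\epsilon}$ satisfy the assumptions of Lemma \ref{weights} b), uniformly in $N$. Each of their derivatives is therefore bounded on $[0,T_*]$ by some $C\sw_n$. Moreover
\begin{equation}\label{wL2}
\sw_n\in L^2(\jp x^{-\gamma}dx)\qquad\text{for all }n\text{ and all }\gamma>0,
\end{equation}
because the $k$-th term has norm at most $D_k^{-\gamma/2+o(1)}$ when $\gamma\le2$.

We extract a subsequence along which each $\zeta_k^N$ converges to some $\zeta_k^\infty$, and $\vu^N$ converges to some $\vu$ in $\mathcal C^\infty_{\rm loc}([0,T_*]\times\R^3)$. The initial value of $\vu$ is the locally finite sum
$$\vu_0=\vb+\sum_{k\ge k_0}\vu_{0,k},\qquad\vu_{0,k}=\vV_k(0)+(\cC_k\zeta_k^\infty)(0)\in\mathcal C_c^\infty .$$
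For each $\epsilon$ we extract a further subsequence along which $\vu^{N,\epsilon}$ converges to some $\vu^\epsilon$. By (\ref{wL2}) and dominated convergence, the pressures also converge in $\mathcal C^\infty_{\rm loc}$, and their limit is given by the usual formula. Thus $\vu^\epsilon$ is a smooth symmetric solution of $(NS)$ on $[0,T_*]\times\R^3$, with initial value $\vu_0$, and
\begin{equation}\label{final}
|\partial_t^i\nabla^j\vu^\epsilon|\le C_{ij}\,\sw_{n(i,j)} .
\end{equation}
By (\ref{gap}), $\max_{\mathcal S}|\vu^\epsilon-\vu|=\epsilon$. The solutions $\vu^\epsilon$, $0\le\epsilon\le D_{k_0}^{-4}$, are therefore pairwise distinct.

\subsection{End of the proof.}

\emph{Theorem \ref{Thm2}.} Here $\rho_k\ge T_k^{1/2-\sqrt{M_k}}$ grows faster than any power of $1/T_k$. If $d_k$ denotes the distance to $\Gamma_k$, we have $m_k\le C\min(\jp{d_k}^{-3},\rho_k\jp{d_k}^{-4})$. Hence
$$\int m_k^2\,\Phi_\delta\,dx\le C\rho_k^{1-\delta}.$$
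As $\delta>1$, the series $\sum_kT_k^{-C}\|m_k\|_{L^2(\Phi_\delta dx)}$ converges for every $C$. By (\ref{final}), all the derivatives of $\vu^\epsilon$ belong to $L^\infty((0,T_*),L^2(\Phi_\delta dx))$. Since $|\nabla^j\vu_{0,k}|\le C_jT_k^{-C_j}m_k$, the required norm of $\vu_0-\vb$ is at most $\eta$ when $k_0$ is large. Finally, Theorem 4 of \cite{FL21} applies to the datum $\vu^\epsilon(T_*)$. It extends $\vu^\epsilon$ to a regular solution of type $(\gamma,\delta)$ on $(0,+\infty)$. \Endproof

\emph{Theorem \ref{Thm3}.} Here $\rho_k=T_k^{1/2-o(1)}$. The field $\vu_{0,k}$ is supported in a set of volume $C\rho_kT_k$, with $|\vu_{0,k}|\le A_k^CT_k^{-1/2}$ and $|\nabla\vu_{0,k}|\le A_k^CT_k^{-1}$. By interpolation,
$$\|\vu_{0,k}\|_{H^\alpha}^2\le A_k^C\rho_kT_k^{-\alpha}=T_k^{1/2-\alpha-o(1)}.$$
So $\|\vu_0-\vb\|_{H^\alpha}\le\eta$ when $k_0$ is large. The same bounds show that $\vu^{N,\epsilon}(0)\to\vu_0$ in $L^2$.

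The classical solutions $\vu^{N,\epsilon}$ are global and satisfy the energy equality. Given $t_1>0$, each of them is bounded in $H^1$, uniformly in $N$, at some time in $(0,t_1/2)$. By local smoothing and Ladyzhenskaya's theorem, they are bounded in all Sobolev spaces on $[t_1,T]$, for every $T$. After a further extraction, the limit $\vu^\epsilon$ is thus global, and it is a strong solution for $t>0$. It satisfies the energy equality between positive times, and $\|\vu^\epsilon(t)\|_2\le\|\vu_0\|_2$. As $\vu^\epsilon(t)\to\vu_0$ locally uniformly when $t\to0$, the convergence holds in $L^2$, and the energy equality extends to $t=0$. The weighted bounds follow from (\ref{wL2}) and (\ref{final}) on $[0,T_*]$, and from the Sobolev bounds afterwards. \Endproof

\end{document}
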